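\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\G{{\mathbb G}}
\def\A{{\mathbb A}}
\def\T{{\mathcal T}}
\def\M{{\mathcal M}}
\def\F{{\mathcal F}}
\def\Kb{{\overline K}}
\def\Gt{{\widetilde\Gamma}}
\def\Ag{{\mathfrak A}_g}
\newcommand{\ws}[1]{\langle #1\rangle}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}

\title{\uppercase{Orbit closures in varieties with several fibrations by commutative groups}}
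\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated group of birational maps of a complex variety of any dimension. Suppose that $\Gamma$ contains translations along fibrations by commutative algebraic groups, and that these fibrations have no common first integral. We prove that either \emph{every} point outside a proper closed subset has a Zariski-dense orbit, or the action has a Kummer factor, coming from an abelian variety or a torus.

The first alternative always holds for groups generated by translations along abelian fibrations without isotrivial part. We also extend to every dimension the Cantat--Dujardin characterization of Kummer groups, for primitive actions and for non-uniruled varieties.

The proofs combine the relative Manin--Mumford theorem and consequences of Ax--Schanuel with a recurrence argument on a compact space of limits of periodic subvarieties.
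\end{abstract}

\section{Introduction}

Our starting point is the work \cite{CTZ} of Corvaja, Tsimerman and Zannier on surfaces with two non-isotrivial elliptic fibrations. They show that the points with finite orbit under non-torsion translations along both fibrations lie on finitely many curves, and they raise the problem of treating higher dimensions. Behind their work is a theorem of Cantat and Dujardin \cite{CD}: over a number field, a group of surface automorphisms with parabolic and loxodromic elements can have a Zariski-dense set of finite orbits only if it comes from an abelian surface.

In higher dimension an orbit can also be trapped in a subvariety of intermediate dimension. We treat all these possibilities together.

\medskip

{\bf Fibrewise translations}. Let $X$ be an irreducible complex variety of dimension $n\ge1$. Topological terms refer to the Zariski topology unless we say otherwise. A point \emph{generates} a connected algebraic group if its multiples are dense.

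\begin{definition}
A map $f\in\Bir(X)$ is a \emph{translation} if there are a dense open set $P\subset X$, a smooth variety $B$, a smooth commutative group scheme $\mathcal G\to B$ with connected fibres of positive dimension, a structure $\pi:P\to B$ of $\mathcal G$-torsor, and a section $\sigma\in\mathcal G(B)$ generating the geometric generic fibre $G$ of $\mathcal G$, such that
$$f(x)=x+\sigma(\pi(x)),\qquad x\in P.$$
\end{definition}

We write $P_f,G_f,\sigma_f$ when necessary. The group $G$ may be an abelian variety, a torus, a vector group, or an extension of these. Nonzero powers and conjugates of translations are translations. For $m\neq0$, the rational functions invariant under $f^m$ are those of $\C(B)$. If a map of infinite order acts on the generic fibre of some fibration as an element of an algebraic group, then one of its powers is a translation: take the Rosenlicht quotient by the identity component of the group it generates.

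Throughout, $\Gamma\subset\Bir(X)$ is a finitely generated group. Our basic hypothesis is
\begin{equation}\tag{H}
\text{\it no nonconstant rational function is invariant under all translations in $\Gamma$.}
\end{equation}

{\bf About the orbits}. We put
$$O(x)=\{\gamma(x):\ \gamma\in\Gamma\text{ is a local isomorphism at }x\}.$$
Allowing every $\gamma$ that is defined at $x$ would only enlarge $O(x)$, so our density statements hold for that convention too.

\medskip

{\bf Goals}. In the absence of invariant functions, the orbits are known to be dense outside a \emph{countable} union of proper subvarieties \cite{AC,BGR}. Such a union could contain all the algebraic points of $X$. We want to decide when a single proper closed subset suffices.

\medskip

{\bf An example}. Let $E$ be an abelian variety or a torus. The group $SL_2(\Z)$ acts on $E^2$, and is generated by the translations $(x,y)\mapsto(x+y,y)$ and $(x,y)\mapsto(x,x+y)$. Hypothesis (H) holds, but every torsion point has a finite orbit. Non-dense orbits remain abundant on the quotient by $\pm1$, and on every variety mapping equivariantly onto it. This suggests the next definition.

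A finite Galois extension $L$ of $\C(X)$ is \emph{admissible} if every element of $\Gamma$ lifts to an automorphism of $L$. We let $X_L$ be the normalization of $X$ in $L$, and $\Gamma_L\subset\Bir(X_L)$ the group of all these lifts.

\begin{definition}
A \emph{Kummer factor} of $\Gamma$ consists of an admissible $L$, an abelian variety or torus $W$ of positive dimension, an action of $\Gamma_L$ by automorphisms of the variety $W$ having a finite orbit, and a dominant equivariant map $\psi:X_L\dashrightarrow W$. If $\psi$ can be taken birational, $\Gamma$ is a \emph{Kummer group}.
\end{definition}

A Kummer factor gives a $\Gamma$-equivariant map $X\dashrightarrow W/F$, where $F=\Gal(L/\C(X))$. Our main result says that there is no other obstruction.

\begin{theorem}\label{T.main}
Under {\rm(H)}, exactly one of the following holds.
\begin{enumerate}
\item[\rm(i)] There is a dense open set $U\subset X$ such that $O(x)$ is dense in $X$ for every $x\in U(\C)$.
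\item[\rm(ii)] The group $\Gamma$ has a Kummer factor.
\end{enumerate}
\end{theorem}

For groups generated by translations, (H) is clearly necessary for (i), so the theorem gives a complete criterion. In the setting of \cite{CTZ}, in any dimension, it yields the following.

\begin{corollary}\label{C.main}
Let $\Gamma$ be generated by translations $f_1,\dots,f_r$ with no common nonconstant invariant function. Suppose that each $G_{f_i}$ is an abelian variety with no nonzero isotrivial factor. Then every point outside a proper closed subset of $X$ has a dense orbit.
\end{corollary}

\begin{proof}[Deduction from Theorem \ref{T.main}]
Suppose that $\psi:X_L\dashrightarrow W$ is a Kummer factor. By Lemma \ref{L.lift} below, $f_i$ lifts to a translation of $X_L$ whose group is isogenous to $G_{f_i}$. Every rational map from such a group to $W$ is constant. Hence $\psi$ is invariant under the lift, and the nonconstant map $X\dashrightarrow W/F$ is invariant under every $f_i$. This is a contradiction.
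\end{proof}

If $X$ and $\Gamma$ are defined over a field $k\subset\C$, alternative (i) has an arithmetic meaning. For every field $k'$ between $k$ and $\C$, a single point of $U(k')$ makes $X(k')$ dense, and $U$ does not depend on $k'$.

\medskip

{\bf Two applications}. Let $X\subset(\P_1)^{n+1}$, $n\ge2$, be a general Calabi--Yau hypersurface of multidegree $(2,\dots,2)$, with coordinates $x_0,\dots,x_n$ and covering involutions $\iota_0,\dots,\iota_n$. For $j\geq1$ the map $\iota_0\iota_j$ has infinite order \cite{CO}. It is a translation along a non-isotrivial genus one fibration, with field of invariants $\C(x_i:i\ne0,j)$. These fields intersect in $\C$, so Corollary \ref{C.main} applies.

Next, let $X$ be a projective irreducible holomorphic symplectic manifold with two distinct non-isotrivial Lagrangian fibrations $X\to B_i$, each carrying a fibrewise translation of infinite order. The generic fibres have Picard number one \cite{O}, so the associated abelian varieties are simple over $\C(B_i)$. They are therefore generated by the translation vectors and have no isotrivial factor. By Fujiki's relation the general fibres of the two fibrations meet, so $X\to B_1\times B_2$ is dominant and there is no common invariant. Again the corollary applies.

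\subsection{A sharper form, and Kummer groups}

As in \cite{CTZ}, only a small part of the group is needed. A closed irreducible $Z\subset X$ is \emph{periodic} under a translation $f$ if it meets $P_f$ and $f^m(Z\cap P_f)=Z\cap P_f$ for some $m\ge1$.

\begin{theorem}\label{T.sharp}
Assume {\rm(H)}, and that $\Gamma$ has no Kummer factor. Then there are finitely many translations $f_1,\dots,f_r\in\Gamma$ and a dense open set $U\subset\bigcap P_{f_i}$ with the following property: no closed irreducible $Z\ne X$ meeting $U$ is periodic under each of the $f_i$ separately.
\end{theorem}

\begin{proof}[Deduction of Theorem \ref{T.main}]
Suppose that there is no Kummer factor, and let $x\in U$. Let $\mathcal C$ be the finite set of components of maximal dimension of the closure of $O(x)$. If $\gamma\in\Gamma$ is a local isomorphism at some point of $Z\in\mathcal C$, then the strict transform of $Z$ belongs to $\mathcal C$. Each member of $\mathcal C$ contains a point of $O(x)$, so some $Z\in\mathcal C$ contains $x$. Since $f_i$ is an automorphism of $P_{f_i}$ and $\mathcal C$ is finite, $Z$ is periodic under each $f_i$. Thus $Z=X$, which is (i).

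Conversely, given a Kummer factor, choose the origin of $W$ in a finite orbit. A subgroup of finite index of $\Gamma_L$ then acts by group automorphisms, so every torsion point has a finite orbit. The points of $X$ which map to the image of a torsion point in $W/F$ are dense. The orbit of each of them lies in finitely many fibres of $X\dashrightarrow W/F$. Hence (i) fails.
\end{proof}

We call $\Gamma$ \emph{primitive} if it preserves no subfield of $\C(X)$ whose transcendence degree over $\C$ lies strictly between $0$ and $n$. For instance, a group of surface automorphisms containing a loxodromic element is primitive.

\begin{theorem}\label{T.kummer}
{\rm(a)} Suppose that $\Gamma$ is primitive and contains a translation. Then either $\Gamma$ is a Kummer group, or every point outside a proper closed subset has a dense orbit.

{\rm(b)} Suppose that $X$ is not uniruled and that {\rm(H)} holds. Then the points with finite orbit are dense if and only if $\Gamma$ is a Kummer group.
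\end{theorem}

\subsection{On earlier work and on the method}

(1) {\bf Finite orbits}. Theorem \ref{T.kummer} extends the birational content of the main theorem of \cite{CD} to every dimension, to birational maps and to complex coefficients. Finite orbits for two abelian fibrations in higher dimension have been confined to proper closed subsets, under suitable hypotheses, by Dolce and Tropeano \cite{DT} and by Dolce, Tropeano and Amerik \cite{DTA}. The latter paper links the problem to the rigidity of isogeny classes, and our Lemma \ref{L.forms}(d) is a statement of that kind. The ideas of reading a finite orbit as a system of torsion conditions, and of using that a translation cannot preserve a degeneration locus in its fibres, are taken from \cite{CTZ}.

\medskip

(2) {\bf Infinite orbits}. For hyperk\"ahler manifolds, ergodicity and the closures of orbits of parabolic automorphisms are studied in \cite{AV,ACa}. For $SL_2$-character varieties, dense orbits are obtained from Dehn twists in \cite{GT,CL}. These works use the particular geometry of the varieties involved.

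\medskip

(3) {\bf The method}. A proper periodic subvariety need not make any section torsion. It only forces some section into a proper subgroup of its fibre, and one such condition is not an unlikely intersection. We therefore pass to a minimal subsystem of a compact space of limits of periodic subvarieties, where every condition that occurs once recurs under many conjugates. If some nonconstant algebraic function is constant on the subvarieties, we obtain torsion values and use the theorem of Gao and Habegger \cite{GH}. If not, we use Gao's finiteness theorem \cite{G3}. In both cases we find an invariant group of sections of finite rank, and its elements are coordinates on a Kummer factor. We do not use the recently announced proof \cite{OAI} of the Zilber--Pink conjecture.

The argument does not compute the open set $U$, and it says nothing about groups containing no translation.

\section{Proofs}

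From now on we assume (H). We put $K=\C(X)$, fix an algebraic closure $\Kb$, and let $\Gt$ be the group of automorphisms of $\Kb$ which extend elements of $\Gamma$. It contains $\Gal(\Kb/K)$ as a normal subgroup, and a finite Galois extension of $K$ is admissible exactly when it is stable under $\Gt$. Objects defined over $\C$ are called \emph{constant}.

We first recall the results on unlikely intersections that we need.

\begin{lemma}\label{L.RMM}
Let $U$ be a smooth irreducible complex variety of dimension $n$, let $\mathcal A\to U$ be the product of an abelian scheme and a split torus, and let $s$ be a section generating the geometric generic fibre. If $s$ takes torsion values on a dense set, then the relative dimension of $\mathcal A$ is at most $2n$.
\end{lemma}

Indeed, the abelian factor has relative dimension at most $n$ by \cite[Theorem 1.1]{GH}. By Laurent's theorem \cite{L} the image of $U$ is dense in the torus, so this factor has dimension at most $n$ too.

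The next lemma is a special case of the weak form of Zilber's conjecture on intersections with tori (\cite{Z}; see also \cite[Theorem 4.6]{K}).

\begin{lemma}\label{L.CIT}
Let $Y$ be an irreducible subvariety of a complex torus. There are finitely many nontrivial characters such that, if an irreducible $Z\subset Y$ lies in a coset of codimension greater than $\dim Y$, then one of them is constant on $Z$.
\end{lemma}

Let $\Ag\to\A_g$ be the universal principally polarized abelian variety with level $3$ structure. We use its uniformization $u:\R^{2g}\times\mathfrak H_g\to\Ag$ in Betti coordinates. For the following facts see \cite{An,M,P,G1} and \cite[Proposition 1.1]{G2}.
\begin{itemize}
\item Components of intersections of weakly special subvarieties are weakly special. Thus an irreducible $Y$ has a weakly special closure $\ws Y$, whose formation commutes with the projection to $\A_g$.
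\item A component of $u^{-1}\ws Y$ projects onto a bounded symmetric domain $D\subset\mathfrak H_g$. Its fibres are translates of $R\otimes\R$ for a fixed subspace $R\subset\Q^{2g}$, which is a sub-Hodge structure at every point of $D$.
\item The domain $D$ is an orbit of $H(\R)^+$, where $H$ is the connected algebraic monodromy group of the abelian scheme over $Y$. The group $H$ is semisimple, and $D$ is the product of the irreducible domains attached to the noncompact simple ideals of $\mathrm{Lie}\,H(\R)$.
\end{itemize}

Put $\delta(Z)=\dim\ws Z-\dim Z$. A closed irreducible $Z\subset Y$ is \emph{weakly optimal} if $\delta(Z')>\delta(Z)$ for every closed irreducible $Z'$ with $Z\subsetneq Z'\subset Y$.

\begin{lemma}[Gao, {\cite[Theorem 1.4]{G3}}]\label{L.Gao}
Let $Y\subset\Ag$ be closed and irreducible. There is a finite list of connected mixed Shimura subdata $(Q,\mathcal Y^+)$, each with a normal subgroup $N\subset Q$, such that every weakly optimal $Z\subset Y$ satisfies $\ws Z=u(N(\R)^+y)$ for some member of the list and some $y\in\mathcal Y^+$.
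\end{lemma}

Each member of the list gives a finite Shimura morphism $\nu:S_Q\to\Ag$ and a quotient Shimura morphism $q:S_Q\to S_{Q/N}$. The varieties $u(N(\R)^+y)$ are the images under $\nu$ of the components of the fibres of $q$. They are weakly special and all have the same dimension.

Finally, we shall use Neumann's separation lemma \cite{N}: if a group acts on a set with all orbits infinite, then any finite subset can be moved off any other finite subset.

\subsection{Three lemmas on translations}

The first lemma is a form of the familiar construction of a quotient by chains of subvarieties (compare \cite{Cam}). A closed set $Z$ is \emph{saturated} for a translation $f$ if $Z\cap P_f$ is a union of fibres of $\pi$.

\begin{lemma}\label{L.chains}
There are translations $f_1,\dots,f_k\in\Gamma$ and a dense open set $U_0\subset X$ such that:
\begin{enumerate}
\item[\rm(a)] a closed set which meets $U_0$ and is saturated for all the $f_i$ equals $X$;
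\item[\rm(b)] a holomorphic map on a connected Euclidean open subset of $X$, whose differential kills the tangent spaces to the fibres of all the $f_i$, is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $X$ smooth. For a word $w=(f_1,\dots,f_k)$ in the translations of $\Gamma$, let $C_w$ be the variety of chains $(x_0,\dots,x_k)$ such that $x_{i-1}$ and $x_i$ lie in the same fibre of $P_{f_i}$. Forgetting $x_k$ makes $C_w$ a torsor, with connected fibres, over a dense open subset of the variety of shorter chains. So $C_w$ is smooth and irreducible. It contains the constant chains at general points.

Let $R_w\subset X\times X$ be the closure of the image of $C_w$ under $(x_0,x_k)$, and choose $w$ with $\dim R_w$ maximal. For any translation $f\in\Gamma$, a general chain may be prolonged by $x_k$ or by $f(x_k)$. Hence $R_{wf}=R_w$, and $R_w$ is stable under $1\times f$.

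For an affine open $U\subset X$, consider the ideal in $\C[U]\otimes_\C K$ of the generic fibre of the second projection $R_w\to X$. It is stable under all translations of $\Gamma$, acting on $K$. It is therefore spanned by elements with coefficients in their fixed field, which is $\C$ by (H). Thus $R_w=X'\times X$ for some $X'$. As $R_w$ contains the diagonal, $X'=X$, and $C_w\to X\times X$ is dominant.

It follows that, for $x_0$ in a dense open set $U_0$, the endpoints of the chains starting at $x_0$ are dense. This gives (a). For (b), the map takes equal values at $x_0$ and $x_k$ for all chains near a general constant chain. By dominance, these pairs $(x_0,x_k)$ fill a set with nonempty Euclidean interior.
\end{proof}

\begin{lemma}\label{L.lift}
Let $L$ be admissible, and let $\F_L$ be the set of translations of $X_L$ which lift translations of $\Gamma$.
\begin{enumerate}
\item[\rm(a)] Every translation $f\in\Gamma$ has a lift in $\F_L$ whose group is an isogenous cover of $G_f$.
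\item[\rm(b)] If $Z$ is periodic under $f$, then each component of the inverse image of $Z\cap P_f$ in $X_L$ is preserved by a power of any lift of $f$.
\item[\rm(c)] An element of $L$ invariant under $\F_L$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widetilde P\subset X_L$ be the normalization of $P=P_f$ in $L$. Every lift of $f$ is an automorphism of $\widetilde P$. As $\widetilde P\to P$ is finite, this gives (b).

Let $\C(\widetilde B)$ be the algebraic closure of $\C(B)$ in $L$. Since $\C(B)$ is algebraically closed in $K$, the group $\Gal(L/K)$ surjects onto $\Gal(\C(\widetilde B)/\C(B))$. So $f$ has a lift $g$ which fixes $\C(\widetilde B)$.

The geometric generic fibre of $\widetilde P$ over $\widetilde B$ is an irreducible finite cover of $G$. Its branch locus is a proper closed subset stable under translation by $\sigma$, hence is empty. In characteristic zero, a connected finite \'etale cover of a connected commutative group is an isogeny $\widetilde G\to G$ of commutative groups, and the lifts of translations of $G$ are the translations of $\widetilde G$. This description of $\widetilde G$ is canonical, so the torsor structure descends to $\C(\widetilde B)$. The map $g$ is translation by a point above $\sigma$, and such a point generates $\widetilde G$. This proves (a).

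The set $\F_L$ is stable under conjugation by $\Gamma_L$. So if an element of $L$ is invariant under $\F_L$, so are its conjugates over $K$. By (a) and (H), its minimal polynomial over $K$ has constant coefficients. This proves (c).
\end{proof}

Let $A$ be an abelian variety over an algebraically closed field of finite transcendence degree over $\C$. Spread it out over a smooth complex variety, and let $D(A)$ be the orbit of the Hodge structure of a fibre under $H(\R)^+$, with $H$ the connected algebraic monodromy group. Put
$$p(A)=\dim D(A).$$
This depends only on the isogeny class of $A$. It is the dimension of the weakly special closure of the image of the moduli map. In particular $p(A)=0$ if and only if $A$ is constant, and $p(A\times A')\le p(A)+p(A')$.

In the next lemma, differential forms defined on dense open subsets of $X$ are identified when they agree on a smaller one. The group $\Gamma$ acts on them.

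\begin{lemma}\label{L.forms}
To each abelian variety $A$ over $\Kb$ one can attach a finite set $\Theta(A)$ of such forms, so that:
\begin{enumerate}
\item[\rm(a)] $\Theta(A)$ depends only on the isogeny class of $A$, and is $\Gt$-equivariant in $A$;
\item[\rm(b)] $\Theta(A)$ is empty if and only if $A$ is constant;
\item[\rm(c)] $\Theta(A\times A')=\Theta(A)\cup\Theta(A')$, and if this union is disjoint then $p(A\times A')=p(A)+p(A')$;
\item[\rm(d)] every element of $\Theta(A)$ has an infinite $\Gamma$-orbit.
\end{enumerate}
In particular, if the isogeny class of $A$ is $\Gt$-invariant, then $A$ is constant.
\end{lemma}

\begin{proof}
Spread $A$ out over a finite \'etale cover $U'$ of a smooth dense open set $U\subset X$, and let $\widetilde U$ be the universal cover. Write $D(A)=\prod D_i$ with irreducible factors. The period map gives holomorphic maps $\widetilde U\to D_i$. None of them is constant: the monodromy is Zariski-dense in $H$, so a subgroup of finite index cannot fix a point of $D_i$.

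Let $\theta_i\ne0$ be the pull-back to $\widetilde U$ of the Bergman form of $D_i$. The group $\pi_1(U')$ permutes the $\theta_i$, so each has a finite orbit under $\pi_1(U)$. The sum of the distinct forms in such an orbit descends to $U$. We let $\Theta(A)$ be the set of these sums. Then (a) and (b) are clear.

The monodromy group of $A\times A'$ is a semisimple subgroup of $H\times H'$ which surjects onto both factors. Each noncompact simple ideal of its real Lie algebra therefore maps isomorphically onto an ideal of one factor or of both, and all noncompact ideals of the factors arise in this way. The corresponding irreducible domains are identified, compatibly with the period maps. This gives the first assertion of (c). An ideal which survives in both factors gives an element of $\Theta(A)\cap\Theta(A')$. If there is none, then $D(A\times A')=D(A)\times D(A')$.

For (d), let $\theta\in\Theta(A)$. Locally, $\theta$ is the pull-back of the Bergman form of a fixed bounded symmetric domain under a nonconstant holomorphic map. Suppose that its orbit is finite, and let $f\in\Gamma$ be a translation. Then $\theta$ is invariant under some $f^m$ with $m\geq1$, so it extends, with the same local description, to $\bigcup_{j\in\Z}f^{mj}(U\cap P)$.

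For very general $b\in B$, the point $m\sigma(b)$ generates $\mathcal G_b$, so this open set contains the whole fibre $P_b$. Pull $\theta$ back along an entire curve $t\mapsto x+\exp(tv)$ in $P_b$. We obtain a pseudo-metric on $\C$ whose curvature is bounded above by a negative constant, because the Bergman metric has negative holomorphic sectional curvature. It vanishes by the Ahlfors--Schwarz lemma. By continuity, the local maps defining $\theta$ kill the tangent spaces to all the fibres of $f$. This holds for every $f$, contrary to Lemma \ref{L.chains}(b).
\end{proof}

\subsection{Limits of periodic subvarieties}

Let $\overline X$ be the normalization of $X$ in $\Kb$. A point $z$ of this scheme is a compatible system of closed irreducible subvarieties $z_L\subset X_L$, for $L$ finite over $K$. Its residue field $\kappa(z)$ is an algebraic closure of $\C(z_K)$.

Let $\T$ be the set of ultrafilters on $\{z\in\overline X:z_K\ne X\}$ which contain all the sets
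\begin{equation}\label{E.filter}
\{z: z_K\text{ meets }U\},\qquad \{z: z_K\text{ is periodic under }f\},
\end{equation}
where $U$ runs through the dense open subsets of $X$ and $f$ through the translations of $\Gamma$. A property holds for \emph{$\omega$-most} $z$ if the set where it holds belongs to $\omega$.

With the Stone topology, $\T$ is compact, and the $\omega$ for which a given property holds for $\omega$-most $z$ form an open and closed subset. Each element of $\Gamma$ is an isomorphism between two dense open sets, and permutes the translations by conjugation. Hence $\Gt$ acts on $\T$ by homeomorphisms. Points of indeterminacy cause no difficulty here.

Any finite collection of varieties, points and morphisms over $\Kb$ spreads out over a dense open subset of some $X_L$. So, for $\omega\in\T$, it specializes to $\kappa(z)$ for $\omega$-most $z$. We write $A_z$, $s(z)$ and so on for the specializations.

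\medskip

{\bf Pairs}. A \emph{pair} is $M=(A,s)$, where $A$ is the product of an abelian variety and a torus over $\Kb$, and $s\in A(\Kb)$ generates $A$. We put $\dim M=\dim A$. We write $(A',s')\le(A,s)$ if some homomorphism $A\to A'$ sends $s$ to $ms'$ with $m\ge1$, and we identify two pairs if each is $\le$ the other. Any point of such a product \emph{spans} a pair: take the identity component of the closure of its multiples, together with a multiple lying in it.

Let $E$ run through $\G_m$ and representatives of the isogeny classes of simple abelian varieties over $\Kb$, chosen constant when possible. Put
$$V_E(M)=(\Hom(A,E)\otimes\Q)\cdot s\ \subset\ E(\Kb)\otimes\Q .$$
By Poincar\'e's reducibility theorem, pairs correspond to families of finite-dimensional $\End(E)\otimes\Q$-subspaces of the $E(\Kb)\otimes\Q$, almost all zero, ordered by inclusion. Thus two pairs have a join and a meet, and
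$$\dim(M\vee M')+\dim(M\wedge M')=\dim M+\dim M'.$$
The join is spanned by $(s,s')$. The group $\Gt$ acts on this lattice.

For $\omega\in\T$, the \emph{defect} $e_\omega(M)$ is the codimension in $A_z$ of the closure of $\Z s(z)$, for $\omega$-most $z$. It is locally constant in $\omega$, and $e_{\gamma\omega}(\gamma M)=e_\omega(M)$. We have
\begin{equation}\label{E.super}
\begin{gathered}
e_\omega(M')\le e_\omega(M)\quad\text{if }M'\le M,\\
e_\omega(M\vee M')+e_\omega(M\wedge M')\ge e_\omega(M)+e_\omega(M').
\end{gathered}
\end{equation}
Indeed, up to isogeny, the closure attached to $M$ maps onto the one attached to $M'$ when $M'\leq M$. Likewise, the closure attached to $M\vee M'$ lies in the fibre product of those attached to $M$ and $M'$ over the one attached to $M\wedge M'$.

\begin{lemma}\label{L.defect}
For every $\omega\in\T$ there is a pair $M$ with $e_\omega(M)>0$.
\end{lemma}

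\begin{proof}
By Lemma \ref{L.chains}(a), there is a translation $f\in\Gamma$ such that $z_K$ is not saturated for $f$, for $\omega$-most $z$. View $G=G_f$ and $\sigma$ over $\Kb$. The fibre of $z_K\cap P$ over the $\kappa(z)$-point of $B$ given by $z$ is nonempty, closed, and stable under $m\sigma(z)$ for some $m\geq1$. If $\sigma(z)$ generated $G_z$, it would be the whole fibre of $P$, and $z_K$ would be saturated since $\pi$ is flat. So $\sigma(z)$ does not generate $G_z$. It is therefore killed by a nonzero homomorphism $\chi$ from $G_z$ to an abelian variety, to $\G_m$ or to $\G_a$.

Write $G$ as an extension of an abelian variety $A$ by $T\times N$, with $T$ a torus and $N$ a vector group. The extension is described by maps $q:\Hom(T,\G_m)\to A^\vee(\Kb)$ and $N^\vee\to H^1(A,\mathcal O_A)$, whose kernels are $\Hom(G,\G_m)$ and $\Hom(G,\G_a)$.

Evaluation at $\sigma$ is injective on $\Hom(G,\G_a)$, so this space has dimension at most one. For $\omega$-most $z$, the linear map $N^\vee\to H^1(A,\mathcal O_A)$ keeps its rank, and evaluation at $\sigma(z)$ remains injective on its kernel. This excludes the target $\G_a$.

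Let $\bar\sigma$ be the image of $\sigma$ in $A$. Choose bases $(\chi_i)_{i\leq a}$ of $\Hom(T,\G_m)$ and $(\chi'_j)_{j\leq b}$ of $\Hom(G,\G_m)$, and let $M$ be the pair spanned by
$$s=\big(\bar\sigma,\ (q(\chi_i))_i,\ (\chi'_j(\sigma))_j\big)\in A\times(A^\vee)^a\times\G_m^b .$$
It suffices to find a homomorphism over $\kappa(z)$ which kills $s(z)$ but not the specialization of the group of $M$.

If the target of $\chi$ is an abelian variety, then $\chi$ factors through $A_z$, onto which that group surjects, and we are done. If the target is $\G_m$, then $\chi$ restricts to a nontrivial character $\chi_0$ of $T$ with $q(\chi_0)(z)=0$. When $q(\chi_0)$ is not torsion, we use the homomorphism $(A^\vee)^a\to A^\vee$ given by the coordinates of $\chi_0$. When $q(\chi_0)$ is torsion, a power of $\chi$ is the specialization of a nontrivial character $\chi'$ of $G$. Then $\chi'(\sigma)$ is not torsion but specializes to $1$, and we use the corresponding character of $\G_m^b$.
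\end{proof}

\subsection{Proof of Theorem \ref{T.sharp}}

If $\T$ is empty, then finitely many of the sets \eqref{E.filter} have empty intersection, which is the conclusion of the theorem. So we assume $\T\ne\emptyset$ and construct a Kummer factor. The main step is the following.

\begin{proposition}\label{P.invariant}
There are a $\Gt$-invariant pair $M$ and an $\omega\in\T$ with $e_\omega(M)>0$.
\end{proposition}

By compactness, $\T$ contains a minimal nonempty closed $\Gt$-invariant subset $\M$. Finitely many translates of any nonempty open subset of $\M$ cover $\M$. We use this as follows.

\begin{lemma}\label{L.minimal}
Let $\omega\mapsto I_\omega$ be a $\Gt$-equivariant map from $\M$ to an ordered set carrying a bounded, strictly increasing, integer-valued rank function. Suppose that every $\omega_0$ has a neighbourhood on which $I_\omega\ge I_{\omega_0}$. Then the $I_\omega$ form a single finite orbit.
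\end{lemma}

\begin{proof}
The map is constant near a point where the rank is maximal. Finitely many translates of this neighbourhood cover $\M$.
\end{proof}

For $\omega\in\M$ put
$$K_\omega=\{h\in\Kb:\ h(z)\in\C\text{ for $\omega$-most }z\}.$$
This is an algebraically closed field containing $\C$. The condition that it contain a given transcendence basis of $K_{\omega_0}$ is open in $\omega$. By Lemma \ref{L.minimal}, with the transcendence degree as rank, the fields $K_\omega$ form a single finite orbit. The proof of the proposition now splits into two cases.

\bigskip
\centerline{{\bf FIRST CASE}: {\it $K_\omega\ne\C$ for all $\omega\in\M$.}}
\medskip

Say that a pair $(A,s)$ is \emph{$\omega$-torsion} if $s(z)$ is torsion for $\omega$-most $z$. The corresponding subvarieties $z_L$ have dense union, so such a pair has dimension at most $2n$ by Lemma \ref{L.RMM}. The join of two $\omega$-torsion pairs is $\omega$-torsion. Hence there is a greatest one, say $M_\omega$.

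By Lemma \ref{L.minimal} the $M_\omega$ form a finite orbit. Their join $M$ is invariant, and $e_\omega(M)\ge e_\omega(M_\omega)=\dim M_\omega$. So it suffices to find one nonzero $\omega$-torsion pair.

The elements of $\Gal(\Kb/K)$ which preserve each of the finitely many fields $K_\omega$ form an open subgroup, normal in $\Gt$. Its fixed field $L$ is admissible. Fix $\omega$. The minimal polynomial over $L$ of an element of $K_\omega$ has its coefficients in $K_\omega$, so $K_\omega\cap L\ne\C$. Write $K_\omega\cap L=\C(Y)$, with a dominant map $\varphi:X_L\dashrightarrow Y$.

By Lemma \ref{L.lift}(c), some $g\in\F_L$ does not leave $\varphi$ invariant. Replacing $g$ by a power does not change its invariants, so we may assume that $g$ preserves the field $\C(Y)$. Let $P,B,\pi,G,\sigma$ now denote the data of $g$, and identify the geometric generic fibre of $\pi$ with $G$. The restriction of $\varphi$ to $G$ is nonconstant, so
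$$H=\{h\in G:\ \varphi(x+h)=\varphi(x)\text{ for general }x\in G\}$$
is a proper algebraic subgroup. It is defined over $\C(B)$.

We claim that there is a dense open $O\subset G$ such that
\begin{equation}\label{E.H}
x,y\in O,\quad\varphi(x)=\varphi(y)\quad\Longrightarrow\quad y-x\in H .
\end{equation}
Choose $O$ so that $\varphi$ is a smooth morphism from $O$ onto its image. Let $R\subset G\times G$ be the closure of $\{(x,y)\in O\times O:\varphi(x)=\varphi(y)\}$. By smoothness, $R$ does not change when $O$ is shrunk. Since translation by $\sigma$ preserves the subfield of functions on $G$ defined by $\varphi$, the set $R$ is stable under $(\sigma,\sigma)$, hence under the diagonal action of $G$. So if $(x,y)\in R$, then $(x',x'+y-x)\in R$ for all $x'$. This gives $y-x\in H$, as claimed.

Statement \eqref{E.H} spreads out to pairs of points lying in the same fibre of $\pi$ and in a dense open subset of $P$. For $\omega$-most $z$, the variety $z_L$ meets this subset, $\varphi$ is constant on it, and it is preserved by some $g^m$ with $m\geq1$, by Lemma \ref{L.lift}(b). Apply \eqref{E.H} to a general $x\in z_L$ and to $y=g^m(x)$. We obtain $m\sigma(z)\in H_z$.

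Over $\Kb$, choose a nonzero quotient $A$ of $G/H$ which is an abelian variety, $\G_m$ or $\G_a$. The image $s$ of $\sigma$ generates $A$, and $s(z)$ is torsion for $\omega$-most $z$. This is impossible for $A=\G_a$, since $s\ne0$ implies $s(z)\ne0$ for $\omega$-most $z$. So $(A,s)$ is a nonzero $\omega$-torsion pair, and the first case is complete.

\bigskip
\centerline{{\bf SECOND CASE}: {\it $K_\omega=\C$ for all $\omega\in\M$.}}
\medskip

Now a given nonconstant element of $\Kb$ stays nonconstant at $\omega$-most $z$. We shall deduce that the defects are bounded independently of the pair. We work in five steps.

\medskip

{\bf Step 1: weakly special closures}. {\it Let $\iota:U\to\Ag$ be a morphism from a dense open subset of some $X_L$. Let $Y$ and $Z$ be the closures of $\iota(U)$ and $\iota(z_L\cap U)$. Then, for $\omega\in\M$ and $\omega$-most $z$,}
\begin{equation}\label{E.ws}
\dim\ws Y-\dim\ws Z\le n .
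\end{equation}

Choose $Z'$ maximal among the closed irreducible subvarieties with $Z\subset Z'\subset Y$ and $\delta(Z')\le\delta(Z)$. It is weakly optimal. By Lemma \ref{L.Gao}, for $\omega$-most $z$ the same morphisms $\nu,q$ describe $\ws{Z'}$ as the image of a component of a fibre of $q$. Let $Z_1$ be an irreducible subvariety of that component with $\nu(Z_1)=Z$.

For $\omega$-most $z$, the variety $Z$ is not contained in any prescribed proper closed subset of $Y$. So we may assume that $Z_1$ lies in a fixed component $Y_1$ of $\nu^{-1}(Y)$ with $\nu(Y_1)=Y$.

Suppose that $q$ is not constant on $Y_1$. Take a nonconstant $h\in\C(Y_1)$ which factors through $q$. For $\omega$-most $z$, it is constant on $Z_1$. The minimal polynomial of $h$ over $\C(Y)\subset\Kb$ has finitely many roots in $\Kb$, all nonconstant, and one of them specializes at $z$ to this constant. This contradicts $K_\omega=\C$.

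So $Y_1$ lies in a fibre of $q$, whence $\dim\ws Y\le\dim\ws{Z'}$. Therefore
$$\dim\ws Y-\dim Y\le\delta(Z')\le\delta(Z)\le\dim\ws Z,$$
which gives \eqref{E.ws}.

\medskip

{\bf Step 2: the moduli stay generic}. {\it For every abelian variety $A$ over $\Kb$ and every $\omega\in\M$, we have $p(A_z)=p(A)$ for $\omega$-most $z$.}

Let $c_\omega(A)\geq 0$ be the value of $p(A)-p(A_z)$ for $\omega$-most $z$. After an isogeny we may apply Step 1 to the zero section, and we get
\begin{equation}\label{E.c}
c_\omega(A)\le n\qquad\text{for all }A\text{ and all }\omega\in\M.
\end{equation}
Also, $c_\omega(A\times A')=0$ implies $c_\omega(A)=0$. Indeed, the domains $D((A\times A')_z)\subset D(A\times A')$ then coincide, and they project onto $D(A_z)$ and $D(A)$.

Suppose that $c_\omega(A)>0$ on a nonempty subset of $\M$. This subset is open, so finitely many of its translates cover $\M$. Let $A^\sharp$ be the product of the corresponding conjugates of $A$. Then $c_\omega(A^\sharp)\ge1$ for \emph{every} $\omega\in\M$, and the same holds for every conjugate of $A^\sharp$.

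By Lemma \ref{L.forms}(d) and Neumann's lemma, there are $\gamma_0,\dots,\gamma_n\in\Gt$ such that the sets $\Theta(\gamma_jA^\sharp)$ are pairwise disjoint. By Lemma \ref{L.forms}(c), $p$ is additive on the product of the $\gamma_jA^\sharp$. It is subadditive on their specializations. Hence
$$c_\omega\Big(\prod_{j=0}^n\gamma_jA^\sharp\Big)\ \ge\ \sum_{j=0}^nc_\omega(\gamma_jA^\sharp)\ \ge\ n+1,$$
contrary to \eqref{E.c}.

\medskip

{\bf Step 3: abelian pairs}. {\it If $M=(A,s)$ with $A$ an abelian variety, then $e_\omega(M)\le n$.}

Put $e=e_\omega(M)$. After an isogeny, $M$ defines a morphism $\iota:U\to\Ag$. Keep the notation of Step 1. Fix $z$ for which the closure of $\Z s(z)$ has codimension $e$ and the conclusions of Steps 1 and 2 hold.

By Poincar\'e's theorem, some endomorphism of $A_z$ with image of dimension $e$ kills $s(z)$. Lift $\iota$ to $\R^{2g}\times\mathfrak H_g$ on a small piece of $z_L$ near a general point. There the endomorphism is given by an integral matrix $\phi$ of rank $2e$. For some $\lambda\in\Z^{2g}$, the lifted piece lies in the special set
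$$\Sigma=\{(v,\tau):\ \phi\text{ is complex linear at }\tau,\ \ \phi v=\lambda\}.$$
Let $\widetilde Z$ be a component of $u^{-1}\ws Z$ containing the piece, and let $\widetilde Y\supset\widetilde Z$ be a component of $u^{-1}\ws Y$. By the minimality of $\ws Z$, we have $\widetilde Z\subset\Sigma$.

By Step 2, $\widetilde Z$ and $\widetilde Y$ project onto the same domain $D$. Their fibres are translates of $R'\otimes\R$ and $R\otimes\R$, with $R'\subset R\subset\Q^{2g}$. It follows that $\phi$ is complex linear on all of $D$, that $\phi(R')=0$, and that $\phi v\in\lambda+\phi(R)\otimes\R$ for all $(v,\tau)\in\widetilde Y$.

Take a very general $x\in U$, so that $s(x)$ generates $A_x$, and lift $\iota(x)$ to $\widetilde Y$. Then $\phi$ is an endomorphism of $A_x$, and $\phi(s(x))$ lies in the abelian subvariety with rational homology $\phi(R)$. Since $\phi(s(x))$ generates $\phi(A_x)$, we get $\dim\phi(R)=2e$. Thus
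$$2e\le\dim R-\dim R'=2(\dim\ws Y-\dim\ws Z)\le2n .$$

{\bf Step 4: toric pairs}. {\it If $M=(T,s)$ with $T$ a torus, then $e_\omega(M)\le n$.}

View $s$ as a morphism from an open set $U\subset X_L$ to the constant torus $T$, and let $aT'$ be the smallest coset containing its image. The characters $\chi$ of $T$ for which $\chi(s(z))$ is torsion form a group of rank $e=e_\omega(M)$. Restriction to $T'$ is injective on this group: if $\chi$ is trivial on $T'$, then $\chi(s)$ is constant, hence torsion, and so $\chi$ is trivial.

Therefore $a^{-1}s(z_L\cap U)$ lies in a coset of codimension $e$ in $T'$. If $e>n$, Lemma \ref{L.CIT} provides a nontrivial character $\chi'$ of $T'$ with $\chi'(a^{-1}s)\in K_\omega=\C$. This contradicts the minimality of $aT'$.

\medskip

{\bf Step 5: an invariant pair}. A connected subgroup of the product of an abelian variety and a torus is the product of its projections. So Steps 3 and 4 give $e_\omega(M)\le2n$ for all pairs $M$ and all $\omega\in\M$. Let $\rho$ be the largest value attained. By Lemma \ref{L.defect}, $\rho>0$. Consider
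$$\mathcal S=\{M:\ e_\omega(M)=\rho\ \text{ for all }\omega\in\M\}.$$
This set is nonempty. Indeed, some pair has defect $\rho$ on a nonempty open subset of $\M$, and the join of finitely many of its conjugates then belongs to $\mathcal S$.

The set $\mathcal S$ is $\Gt$-stable, and it is closed under meets by \eqref{E.super} and the maximality of $\rho$. Hence it has a unique element of smallest dimension, which is $\Gt$-invariant. This completes the second case and proves Proposition \ref{P.invariant}. \qed

\bigskip

{\bf Construction of the Kummer factor}. Let $M=(A,s)$ and $\omega$ be as in the proposition. By Lemma \ref{L.forms}, $A$ is constant. For $\omega$-most $z$, the point $s(z)$ is killed by a nonzero homomorphism to a simple factor of $A$, and such homomorphisms are constant.

So there is a constant group $E$, either $\G_m$ or a simple abelian variety, with the following property. The space $V=V_E(M)\subset E(\Kb)\otimes\Q$ is finite-dimensional and stable under $\Gt$ and $\End(E)$, and for $\omega$-most $z$
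$$N_z=\{w\in V:\ w(z)=0\text{ in }E(\kappa(z))\otimes\Q\}\ne0 .$$
Note that $N_z$ contains no nonzero constant.

The kernel of the action of $\Gal(\Kb/K)$ on $V$ is open, and normal in $\Gt$. Its fixed field $L$ is admissible, and $V\subset E(L)\otimes\Q$. Let $\Delta$ be the subgroup of $\Gamma_L$ generated by $\F_L$. It is normal.

Let $g\in\F_L$, and let $w\in E(L)$ have its class in $V$. We claim that
\begin{equation}\label{E.affine}
\text{on the geometric generic fibre $G_g$, $w$ is a translate of a homomorphism.}
\end{equation}
If $E$ is an abelian variety, this holds for every rational map $G_g\dashrightarrow E$. If $E=\G_m$, the zeros and poles on $G_g$ of all the elements of $V$ form a finite union of divisors. This union is stable under $\sigma_g$, hence empty. So $w$ is a unit on $G_g$, and by Rosenlicht's theorem it is a scalar multiple of a character. This proves \eqref{E.affine}. In particular, $(g-1)^2=0$ on $V$.

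By Lemma \ref{L.lift}(b), for $\omega$-most $z$ the space $N_z$ is stable under a power of $g$. As $g$ is unipotent on $V$, it is stable under $g$. Finitely many elements of $\F_L$ span the same subspace of $\End(V)$ as all of $\F_L$. So we can fix $z$ such that $N_z$ is nonzero and $\Delta$-stable.

Let $N\subset N_z$ be a minimal nonzero subspace stable under $\Delta$ and $\End(E)$. The action of $\Delta$ on $N$ is nontrivial. Otherwise, take $w\in E(L)$ representing a nonzero element of $N$. Each $g\in\F_L$ would change $w$ by a torsion point. Then $w$ would be invariant under a power of $g$, hence under $g$, and so would be constant by Lemma \ref{L.lift}(c). But $N_z$ contains no nonzero constant.

Put $V'=\sum_{\gamma\in\Gamma_L}\gamma N$. Under $\Delta$ and $\End(E)$, this is a sum of simple modules on which $\Delta$ acts nontrivially. So it has no nonzero $\Delta$-fixed vector, and in particular no nonzero constant.

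Let $\Lambda$ be the group of those $w\in E(L)$ whose class lies in $V'$. Then $\Lambda\cap E(\C)=E_{\rm tors}$. The quotient $\Lambda/E_{\rm tors}$ is a subgroup of finite rank of the free abelian group $E(L)/E(\C)$, so it has a finite basis $w_1,\dots,w_k$, with $k\geq1$. Consider
$$\psi=(w_1,\dots,w_k):X_L\dashrightarrow E^k .$$
For $\gamma\in\Gamma_L$ we have
\begin{equation}\label{E.equiv}
\psi\circ\gamma=a_\gamma\psi+t_\gamma,\qquad a_\gamma\in GL_k(\Z),\quad t_\gamma\in E^k_{\rm tors}.
\end{equation}
So $\Gamma_L$ acts by automorphisms on the closure $W$ of the image of $\psi$, and $\dim W>0$.

By \eqref{E.affine}, for $g\in\F_L$ the map $\psi$ sends the geometric generic fibre of $g$ onto a coset of a connected subgroup $S_g\subset E^k$. Such a subgroup is defined over $\C$, and it stabilizes $W$. Let $S=\sum_g S_g$. The map $X_L\dashrightarrow W/S$ is invariant under $\F_L$, hence constant. Thus $W$ is a coset of $S$.

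If $\chi:E^k\to E$ is a homomorphism killing $S$, then $\chi\circ\psi$ is a constant element of $\Lambda$, hence torsion. So $W$ is a torsion coset. With a torsion point as origin, it is an abelian variety or a torus.

Finally, $\Gamma_L$ is finitely generated. By \eqref{E.equiv} it therefore preserves $W\cap E^k[m]$ for all sufficiently divisible $m$, so it has finite orbits on $W$. Hence $\psi$ is a Kummer factor, and Theorem \ref{T.sharp} is proved. \qed

\subsection{Proof of Theorem \ref{T.kummer}}

(a) The functions invariant under all translations of $\Gamma$ form a $\Gamma$-stable subfield of transcendence degree less than $n$. By primitivity it is $\C$, so (H) holds. By Theorem \ref{T.main} we may assume that there is a Kummer factor $\psi:X_L\dashrightarrow W$. Primitivity, applied to $X\dashrightarrow W/F$, shows that $\psi$ is generically finite.

Let $\widetilde W$ be the normalization of $W$ in $L$. The group $\Gamma_L$ acts on it by automorphisms. By purity, the branch locus of $\widetilde W\to W$ is an invariant divisor $D$. Suppose that $D\ne\emptyset$. Let $W'$ be the quotient of $W$ by the identity component of the stabilizer of $D$. Then $\dim W'>0$, and $\Gamma_L$ acts on $W'$ preserving a divisor $D'$ with finite stabilizer.

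Only finitely many automorphisms of $W'$ preserve $D'$. For an abelian variety this holds because $D'$ is ample. For a torus, the Newton polytope of $D'$ has full dimension and is preserved up to translation by the linear parts, which therefore form a finite group. So $\Gamma_L$ has nonconstant invariant functions, contrary to Lemma \ref{L.lift}(c).

Hence $\widetilde W\to W$ is \'etale, and $\widetilde W$ is again an abelian variety or a torus. The inverse image of a finite orbit in $W$ is finite, and $X_L\dashrightarrow\widetilde W$ is birational. So $\Gamma$ is a Kummer group.

\medskip

(b) A Kummer group has a dense set of finite orbits, coming from torsion points. Conversely, suppose that the points with finite orbit are dense. Such a point is periodic under $f$ whenever it lies in $P_f$. So there is $\omega\in\T$ such that $z_K$ is a point for $\omega$-most $z$.

As $X$ is not uniruled, each $G_f$ is an abelian variety. The pairs $(G_f,\sigma_f)$ are $\omega$-torsion and are permuted by $\Gt$. By Lemma \ref{L.RMM} their finite joins have bounded dimension. Hence all of them together have a join $M$, which is $\Gt$-invariant. By Lemma \ref{L.forms} its group is constant.

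Let $L$ be the fixed field of the kernel of the Galois action on $\bigoplus_EV_E(M)$. It is admissible. Evaluation at $\sigma_f$ embeds $\Hom_{\Kb}(G_f,E)$ Galois-equivariantly into $V_E(M)$. So all these homomorphisms are defined over $L$, hence over the algebraic closure $\C(\widetilde B)$ of $\C(B)$ in $L$. The group of the lifted translation is therefore isogenous over $\C(\widetilde B)$ to a constant abelian variety. This abelian variety acts birationally on $X_L$, and its general orbits are the fibres of the lift.

The variety $X_L$ is not uniruled. By Hanamura's theorem \cite{H}, it has a smooth projective model $X'$ such that $\Aut^0(X')$ is an abelian variety through which every birational action of a connected algebraic group factors. By Lemma \ref{L.lift}(c), $\Aut^0(X')$ has no nonconstant invariant function. So it has a dense orbit, which is also closed. Thus $X'$ is an abelian variety, $\Gamma_L$ acts on it by automorphisms, and $X$ is birational to $X'/F$.

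It remains to find a finite orbit. Identify dense open subsets of $X$ and $X'/F$, and choose in them a point $x$ with $O(x)$ finite. Then $x$ is an isolated point of its orbit in $X'/F$. By homogeneity, all points of this orbit are isolated, so it is finite. Its inverse image in $X'$ is a finite $\Gamma_L$-invariant set. Hence $\Gamma$ is a Kummer group. \qed

\end{document}
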